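\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bu}{\mathbf u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fM}{\mathfrak M}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
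\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\s}{\sigma}
\newcommand{\ph}{\varphi}
\newcommand{\nb}{\nabla}
\newcommand{\dt}{\partial_t}
\newcommand{\dd}{\mathrm d}
\newcommand{\les}{\lesssim}
\newcommand{\bN}{\overline N}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Ergodicity for the fractional hyperbolic $\Phi^4_3$-model]
{On uniqueness in law and ergodicity for the fractional hyperbolic $\Phi^4_3$-model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35L71, 37A25, 60H15, 60H17}
\keywords{stochastic nonlinear wave equation; stochastic quantisation; ergodicity; Gibbs measure}

\begin{abstract}
We consider the damped cubic wave equation on the $3$-dimensional torus with
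dispersion $(1-\Delta)^\al$ and space-time white noise. For every
$\frac67<\al\le1$ we prove that the renormalised stationary approximations converge
in law, along the whole sequence, and that the limit is a mixing Markov process
which does not depend on the choice of cutoff. The case $\al=1$ is the hyperbolic
$\Phi^4_3$-model, smaller values of $\al$ are more singular, and $\al=\frac67$ is
critical for the probabilistic scaling. The proof is based on a regularity estimate
for the Kolmogorov equation and needs no pathwise solution theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $0<\al\le1$ and $\la>0$. The subject of this paper is the equation
\begin{equation}\label{NLW}
\dt^2u+\dt u+(1-\Delta)^\al u+\la u^3-\infty\cdot u=\sqrt2\,\xi,
\qquad (t,x)\in\R_+\times\T^3,
\end{equation}
where $\T=\R/2\pi\Z$ and $\xi$ is space-time white noise. To give it a meaning, put
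$A=(1-\Delta)^\al$, fix a real even function $\chi\in C_c^\infty(\R^3)$ equal to $1$
near the origin, and let $\Pi_N$ be the Fourier multiplier $\chi(k/N)$. We study the
system for $\bu_N=(u_N,v_N)$,
\begin{equation}\label{NLWN}
\begin{cases}
\dt u_N=v_N,\\
\dt v_N=-v_N-Au_N-\Pi_N\big(\la(\Pi_Nu_N)^3+c_N\Pi_Nu_N\big)+\sqrt2\,\xi .
\end{cases}
\end{equation}
Let $\mu$ be the centred Gaussian measure with covariance
$\Sigma=\operatorname{diag}(A^{-1},1)$. Then \eqref{NLWN} preserves the Gibbs measure
\[
d\rho_N\propto\exp\Big(-\int_{\T^3}\tfrac\la4(\Pi_Nu)^4+\tfrac{c_N}2(\Pi_Nu)^2\,dx\Big)d\mu(u,v).
\]
Our result is the following.

\begin{theorem}\label{THM}
Let $\frac67<\al\le1$ and $\la>0$. There are constants $c_N$ such that the
stationary solutions $\bu_N$ of \eqref{NLWN}, with one-time law $\rho_N$, have the
following properties.
\begin{enumerate}
\item[(i)] As $N\to\infty$, the finite-dimensional distributions of $\bu_N$ in
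$H^{-1}\times H^{-2}$ converge to those of a stationary Markov process $\bu=(u,v)$,
and $u_N\to u$ in law in $C(\R_+;H^{-1})$. The law of $\bu$ does not depend on $\chi$,
and its one-time law $\rho$ is not Gaussian.
\item[(ii)] The semigroup $\cP_t$ of $\bu$ satisfies, for every $F\in L^2(\rho)$,
\[
\lim_{t\to\infty}\Big\|\cP_tF-\int F\,d\rho\Big\|_{L^2(\rho)}=0 .
\]
\end{enumerate}
\end{theorem}

The adjoint of $\cP_t$ is its conjugate under $v\mapsto-v$. Hence (ii) shows that
every initial law which is absolutely continuous with respect to $\rho$ converges to
$\rho$ in total variation, and that $\rho$ is the only invariant law in this class.
Birkhoff's theorem gives, for bounded measurable $F$,
\[
\lim_{T\to\infty}\frac1T\int_0^TF(u(t))\,dt=\int F(u)\,d\rho\qquad\text{a.s.}
\]

Equation \eqref{NLW} is the canonical stochastic quantisation \cite{RSS} of the
fractional $\Phi^4$ measure. It plays the role of the $\Phi^4$ wave equation in the
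spectral dimension $d=3/\al$, and Theorem~\ref{THM} covers $3\le d<\frac72$. On the
parabolic side, ergodicity follows from the strong Feller property \cite{HM,TW}, and
a priori bounds are known in all dimensions $d<4$ \cite{CMW,DGR,EW}. Forlano and
Tolomeo \cite{FT} asked how much of this long-time theory survives for the wave
equation, where the strong Feller property fails.

Ergodicity was proved by Tolomeo in dimension one \cite{T1}, by Forlano and Tolomeo
for a model of all dimensions below two \cite{FT}, and by Tolomeo \cite{T2} for the
two-dimensional dynamics of \cite{GKOT}. On $\T^3$, Liu, Tzvetkov and Wang \cite{LTW}
constructed the Gibbs dynamics of \eqref{NLW} for $\al>1$; see also \cite{Liu}. For
$\al=1$, Bringmann, Deng, Nahmod and Yue \cite{BDNY} constructed the dynamics without
damping and noise. Recently Barashkov, Di Ges\`u and Laarne \cite{BDL} proved
exponential decay in $L^2$ for the two-dimensional model and, uniformly in the mesh,
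for lattice approximations of \eqref{NLW} with $\al=1$. They list the construction of
the corresponding continuum dynamics as open, and suggest trying methods based on the
generator. Theorem~\ref{THM} gives such a construction, in law, and extends it to
$\al<1$.

\begin{remark}
The exponent $\frac67$ has a simple heuristic meaning. At frequency $L$ and time $t$,
the variance of the first Picard iterate is $tL^{6-7\al}$ times that of the linear
solution. Thus $\al>\frac67$ is the whole subcritical range for the probabilistic
scaling of Deng, Nahmod and Yue \cite{DNY}. We prove nothing for $\al\le\frac67$.
\end{remark}

\begin{remark}
By uniqueness in law we mean that the approximations \eqref{NLWN} have a single
limit, the same for all $\chi$. We do not prove pathwise uniqueness or treat
deterministic initial data. We also give no rate in (ii), and we do not exclude
invariant measures singular to $\rho$.
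\end{remark}

\subsection{Change of variables and construction of the flow}
We never expand the solution. Instead we move $\rho_N$ to a measure whose
frequencies above a scale $K$ are almost Gaussian. The map is a perturbative version
of the transport along the Polchinski flow of Kim and Milman \cite{KM} and Shenfeld
\cite{Sh}; see also \cite{BBD}, and \cite{LL} for another use of this flow in kinetic
equations. In the new variables the interaction at frequency $L$ has size about
$L^{3-3\al}$. Dispersion reduces its integral over a time $\s$ to about
$L^{3-7\al/2}\s^{1/2}$, which is summable over dyadic $L$ precisely when
$\al>\frac67$.

This lets us compare the generators at two cutoffs on smooth observables, by Young
integration. Related ideas appear in the unbounded rough drivers of Bailleul and
Gubinelli \cite{BG}, and in the generator approach to uniqueness of Gubinelli and
Perkowski \cite{GP}.

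\subsection{Regularity of the semigroup and ergodicity}
The comparison works only for a short time, so the main difficulty is to show that
observables stay smooth. In time $\s$, the noise smooths at distance $\s^{1/2}$. On
functions with this resolution the interaction has size $\s^{-1/2}L^{3-7\al/2}$,
which is large. However, each \emph{commutator} with the interaction gains a factor
$\s^{1/2}$, a cancellation in the spirit of DiPerna and Lions \cite{DL}. We use this
to correct derivatives so that they almost commute with the flow. An induction on
$\s$ then shows that the semigroup with cutoff $M$ smooths bounded functions, with a
loss of only $M^\ep$. Both parts of Theorem~\ref{THM} follow from this estimate.

\medskip\noindent\textbf{Notations.}
We write $\jb k=(1+|k|^2)^{1/2}$ and $\om=\jb\nb^\al$. Let $E_L$ be the space of real
trigonometric polynomials with frequencies $\jb k\le L$. Gradients refer to the $L^2$
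inner product, and Wick products to $\mu$. Fix a smooth nonincreasing $\psi$ with
$\psi=1$ on $[0,\frac12]$ and $\psi=0$ on $[1,\infty)$. Then $P_L=\psi(\jb\nb/2L)$ is
the identity on $E_L$. We set
\begin{equation}\label{expo}
\theta=\tfrac32-\al,\qquad \ka=\tfrac{7\al-6}{20},\qquad h_L=L^{\theta+\ka},\qquad
g_L=L^{3-4\al+3\ka}=L^{-\al/2-7\ka}.
\end{equation}
Here $L^\theta$ is the typical size of the field at frequency $L$. All constants are
uniform in $N$, which is assumed large. We write $O(L^{-\infty})$ for a quantity which
is $O(L^{-p})$ for all $p$.

\section{Preliminaries}

\subsection{The effective potential}
Choose $\bN=C_\chi N$ so that $\psi(\jb\nb/\bN)\Pi_N=\Pi_N$. A dot denotes
$-L\partial_L$. For $1\le L\le\bN$ put
\[
Q_L=\Pi_N\psi(\jb\nb/L),\qquad C_L=-2A^{-1}Q_L\dot Q_L .
\]
Thus $Q_1=0$ and $Q_{\bN}=\Pi_N$. The multipliers $\dot Q_L$ and $C_L$ are supported in
$L/2\le\jb p\le L$, and $|\partial_p^wC_L(p)|\les L^{-2\al-|w|}$.

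We solve Polchinski's equation \cite{Pol} to order $40$ in $\la$, by the induction of
\cite{KKS}. The \emph{mass} of a translation-invariant monomial
$\int y(x_1,\dots,x_n)\prod f(x_i)\,dx$ is the $L^1$ norm of $y$.

\begin{lemma}\label{LEM:V}
There are even translation-invariant polynomials
\[
V_L(f)=\sum_{j=1}^{40}\la^jV^j_L(f)=\int\Big(\frac\la4f^4+\frac{m_L}2f^2\Big)dx+Y_L(f),
\qquad Y_{\bN}=0,
\]
such that on $E_L$, up to an additive constant,
\begin{equation}\label{pol}
\dot V_L-\tfrac12\Tr(C_L\nb^2V_L)+\tfrac12\jb{\nb V_L,C_L\nb V_L}
=\tfrac12\sum_{j+j'>40}\la^{j+j'}\jb{\nb V^j_L,C_L\nb V^{j'}_L}.
\end{equation}
The part of $Y_L$ of order $j$ and degree $n$ vanishes unless $j\ge2$ and
$n\le2j+2$, and has mass $\les L^{2\al}h_L^{2-n}g_L^j$. The part of $m_L$ of order
$j$ is $O(L^{2\al}g_L^j)$, and the first-order part is $-3\la\E_\mu(Q_Lu(0))^2$. For
fixed $L$, all coefficients converge as $N\to\infty$ to limits independent of $\chi$.
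\end{lemma}

\begin{proof}
We construct the Fourier kernel $V^{j,n}_L(p)$ of the part of degree $n\le 2j+2$ for all
real momenta with $\sum p_i=0$. Up to combinatorial constants, \eqref{pol} reads
\begin{equation}\label{flow}
\begin{split}
\dot V_L^{j,n}(p)={}&\sum_{k\in\Z^3}C_L(k)V_L^{j,n+2}(p,k,-k)\\
&-\sum V_L^{j_1,n_1}(p_I,-q)\,C_L(q)\,V_L^{j_2,n_2}(p_{I^c},q),
\end{split}
\end{equation}
where $j_1+j_2=j$, $n_1+n_2=n+2$ and $q=\sum_{i\in I}p_i$. Let
$e_{j,n}=3-n\theta+j(3-4\al)$. The kernel $V^{1,4}$ is the constant corresponding to
$\frac14\int f^4$. If $e_{j,2}\ge0$, we take $V^{j,2}_{\bN}$ to be the constant for
which $V_1^{j,2}(0)=0$. All other kernels vanish at $L=\bN$. We claim that
\begin{equation}\label{kks}
|\partial_p^wV_L^{j,n}(p)|\les_{w,\ep}L^{e_{j,n}-|w|+\ep}\qquad\text{if }\max|p_i|\le2L .
\end{equation}

Induct upwards in $j$ and downwards in $n$. Since $2\theta=3-2\al$, the right side of
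\eqref{flow} obeys \eqref{kks}. If $e_{j,n}-|w|<0$, we integrate from $\bN$. For
$j\ge2$ this covers $n\ge4$, because then $e_{j,n}\le3-4\al$. It also covers $n=2$ and
$|w|\ge1$, because $e_{j,2}\le6-6\al<1$. For $j=1$ the kernels do not depend on $p$.
In the remaining case $n=2$, $w=0$, $e_{j,2}\ge 0$, we integrate from $L=1$ at $p=0$
and use the mean value theorem in $p$. This proves \eqref{kks}.

For fixed $L$, the multiplier $C_L$ is eventually independent of $N$ and $\chi$. The
same induction and dominated convergence therefore give the limits. Finally, we put
the values $V^{j,2}_L(0)$ into $m_L$, and define $Y_L$ by applying the remaining terms
with $j\ge2$ to $P_Lf$. The bounds on the masses follow from \eqref{kks} and Poisson
summation.
\end{proof}

The constant in Theorem~\ref{THM} is $c_N=m_{\bN}$. Note that $|m_L|\les L^{2\theta}$.

\subsection{The transport map}
Let $\tau$ be smooth, odd and nondecreasing, with $\tau(x)=x$ on $[-1,1]$,
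$|\tau(x)|\le|x|$, and $\tau$ constant on $[2,\infty)$. Put
$\tau_L=h_L\tau(\cdot/h_L)$, and define $U_L$ by $U_L''=3\tau_L^2$ and
$U_L(0)=U_L'(0)=0$. Then $U_L(x)\le x^4/4$, with equality for $|x|\le h_L$. With
$f=Q_L\ph$, set
\begin{align*}
W_L(\ph)&=\int\Big(\la U_L(f)+\frac{m_L}2f^2\Big)dx+Y_L(\tau_L(f)),\\
Z_L(\ph)&=-A^{-1}\dot Q_L\,(\nb V_L)(\tau_L(f)).
\end{align*}
Both depend only on the $E_L$-component of $\ph$, and $Z_L$ takes values in $E_L$.
From now on $L\ge L_0$, for a large constant $L_0$. Then $W_L$ is bounded below, and
we define the probability measure $d\nu_L\propto e^{-W_L}d\mu$.

Say that a $j$-linear map from functions to functions has \emph{size} at most $s$ if
the absolute value of its kernel, integrated over any $j$ of its $j+1$ variables, is
at most $s$. Let $Z^0_L(\ph)=-\la A^{-1}\dot Q_L\wick{(Q_L\ph)^3}$, and let $\dd^j$
denote the $j$-th derivative in $\ph$. Lemma~\ref{LEM:V} gives, for $j\ge0$,
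\begin{align}
\dd^jZ_L(\ph)&\ \text{ has size }\les h_L^{1-j}g_L,\label{Z1}\\
\dd^j(Z_L-Z_L^0)(\ph)&\ \text{ has size }\les h_L^{1-j}g_L^2
\quad\text{if }\|Q_L\ph\|_\infty<h_L.\label{Z2}
\end{align}
Let $\Theta_{K,L}\ph=\ph_L$ solve $\dot\ph_L=Z_L(\ph_L)$ with $\ph_K=\ph$, where $K$
and $L$ may be in either order. We let these maps act trivially on $v$. By \eqref{Z1},
\begin{equation}\label{shift}
\|\ph_L-\ph_K\|_\infty\les(1+h_Lg_L)\log L\les L^\theta\qquad(K\le L).
\end{equation}

For $K\le M$ let $\nu^M_K$ be the image of $\nu_M$ under $\Theta_{M,K}$. The
continuity equation gives $d\nu^M_K\propto\exp(-W^M_K)\,d\mu$, where
\begin{equation}\label{WMK}
W^M_K=W_K-\int_K^MR_L\circ\Theta_{K,L}\,\frac{dL}L,\qquad
R_L=\dot W_L+\jb{Z_L,\nb W_L+A\ph}-\operatorname{div}Z_L .
\end{equation}
The function $R_L$ and each of its derivatives are bounded by a power of
$L(1+\|P_L\ph\|_\infty)$. Where $\|Q_L\ph\|_\infty<h_L$, it equals the left side of
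\eqref{pol} evaluated at $Q_L\ph$. We discard the additive constant. Since
$L^{2\al}h_L^2g_L^{41}\le L^{-10}$, we get for $j\ge0$
\begin{equation}\label{R}
\text{the kernel of $\dd^jR_L(\ph)$ has $L^1$ norm }\les L^{-10}h_L^{-j}
\quad\text{if }\|Q_L\ph\|_\infty<h_L .
\end{equation}

\subsection{Bounds on the measures}
The next lemma uses the maximum principle, as in \cite{MW}. It is needed at one scale
only.

\begin{lemma}\label{LEM:max}
Under $\nu_L$, the $E_L$-component $\ph$ of the field satisfies
$(\E\|\ph\|_\infty^p)^{1/p}\les_{p,\ep}L^{\theta+\ep}$.
\end{lemma}

\begin{proof}
We may assume that $\ep<\ka$ and that $L$ is large. Write $Q=Q_L$, $U=U_L$,
$\ell=L^{\theta+\ep}$ and $\tn f=(\E\|f\|_\infty^p)^{1/p}$. On $E_L$, take jointly
stationary solutions of
\[
(\dt+A)\ph=-\nb W_L(\ph)+\sqrt2\,\xi,\qquad(\dt+A)X=\sqrt2\,\xi .
\]
They exist by the Krylov--Bogolyubov argument. All moments of $\|X\|_\infty/\ell$ are
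bounded. Put $w=\ph-X$, $f=Q\ph$ and $\gamma=\la\sup U''\sim h_L^2$. Then
\[
\begin{split}
(\dt+A+\gamma)w={}&\big[\gamma w-\la U'(w+QX)\big]+\la\big[U'(w+QX)-U'(f)\big]\\
&+\la(1-Q)U'(f)+e,
\end{split}
\]
where $\tn e\les L^{2\theta}(\tn w+\ell)$ by Lemma~\ref{LEM:V}.

As $\al\le1$, the semigroup $e^{-tA}$ contracts $L^\infty$. On stationary processes,
$(\dt+A+\gamma)^{-1}$ therefore has norm at most $\gamma^{-1}$. Its product with $1-Q$
has norm $\les L^{-2\al}$, by a dyadic decomposition. In particular
$\tn{(1-Q)w}\les\gamma L^{-2\al}(\tn w+\ell)$. Since
$\gamma^2L^{-2\al}\les L^{2\theta}$, we obtain
\[
\gamma\tn w\le\tn{\gamma w-\la U'(w+QX)}+CL^{2\theta}(\tn w+\ell).
\]
For real $x,y$ we have
\[
|\gamma x-\la U'(x+y)|\le(\gamma-c\ell^2)|x|+C(\ell+|y|)^3 .
\]
Indeed, if $|x|\ge2(\ell+|y|)$, then $\la U'(x+y)$ has the sign of $x$, and its
modulus lies between $c\ell^2|x|$ and $\gamma|x|+\la|y|^3$. The other case is
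immediate. Hence $c\ell^2\tn w\le C\ell^3+CL^{2\theta}\tn w$. As $\tn w$ is finite and
$\ell^2\gg L^{2\theta}$, we conclude that $\tn w\les\ell$.
\end{proof}

We write $\nu^M=\nu^M_{L_0}$, and call $\by=(y,v)=\Theta_{M,L_0}(u,v)$ the
\emph{reference variables}. For dyadic $K$, define the convex set
\[
\cG_K=\big\{\by:\|P_Ly\|_\infty\le L^{\theta+\ka/2}\text{ for all dyadic }L\ge K\big\}.
\]

\begin{lemma}\label{LEM:meas}
Let $K$ be dyadic and large, and let $K\le M\le\bN$. Then
$\nu^M(\cG_K^c)=O(K^{-\infty})$, and on $\cG_K$ we have
\[
\frac{d\nu^M}{d\nu^K}=1+O(K^{-10}),\qquad C(K)^{-1}\le\frac{d\nu^M}{d\mu}\le C(K).
\]
\end{lemma}

\begin{proof}
If $K\le M\le2K$, the first claim follows from Lemma~\ref{LEM:max} and \eqref{shift},
because the modes outside $E_M$ are Gaussian. On $\cG_K$, \eqref{shift} gives
$\|Q_L\Theta_{L_0,L}y\|_\infty<h_L$ for all $L\ge K$. By \eqref{WMK} and \eqref{R},
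$W^M_{L_0}-W^K_{L_0}=O(K^{-10})$ on $\cG_K$, for all $M\ge K$.

These two facts show that the ratio of the normalising constants of $\nu^M$ and
$\nu^K$ is $1+O(K^{-10})$ when $M\le2K$. Multiplying over dyadic scales, the same
holds for all $M\ge K$. This proves the first density bound. The second follows, since
$W_{L_0}^K$ is bounded on $\cG_K$. Finally, for dyadic $K\le L\le M/2$,
\[
\nu^M(\cG_{2L}\setminus\cG_L)\les\nu^{2L}(\cG_L^c)=O(L^{-\infty}).
\]
Summing over $L$ gives the first claim in general.
\end{proof}

\section{Calculus for the Kolmogorov equation}\label{SEC:calc}

By the \emph{$L$-dynamics} we mean the equation
\begin{equation}\label{Ldyn}
\dt^2u+\dt u+Au+\nb W_L(u)=\sqrt2\,\xi,
\end{equation}
which preserves $\nu_L$. Its modes outside $E_L$ evolve linearly and independently.

Fix $0<\eta\le\ka^2/200$. Let $M\le\bN$ be large, and let $K$ be dyadic with
$K\le M^\eta<2K$. We work on $\bE=E_M\times E_M$, and use a time step $\s$ with
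\[
M^{-C}\le\s\le\s_*:=K^{-10/\ka},\qquad\text{so that}\quad\s_*^{-1}\le M^{\ka/20}.
\]
We write $X\prec Y$ if $\|X\|_{L^p(\nu_K)}\les_{p,\ep}M^\ep Y$ for all $p<\infty$ and
$\ep>0$, and $\|\cdot\|$ is the norm of $L^2(\nu_K)$. A function of $\bx\in\bE$ is
\emph{tame} if it and each of its derivatives are bounded by a power of $M(1+|\bx|)$,
independent of $M$. For tame $F$ and $K\le L\le M$, Lemmas~\ref{LEM:max} and
\ref{LEM:meas} give
\begin{equation}\label{equiv}
\|F\|_{L^2(\nu^L_K)}\sim\|F\|\quad\text{up to an additive error }O(M^{-\infty}).
\end{equation}

We describe the $L$-dynamics in the variables $\bx=(\ph,v)=\Theta_{L,K}(u,v)$. Put
\[
J_L=(\dd\Theta_{K,L})^{-1},\qquad B_L=J_L\,(\dd Z_L)\circ\Theta_{K,L},\qquad
b_L=J_L^T\nb W^L_K .
\]
Then $J_L=1+\int_K^LB_{L'}\,dL'/L'$. The Hamiltonian part of the generator of
\eqref{Ldyn} has bilinear form
$\int(\nb_vF\cdot\nb_uG-\nb_uF\cdot\nb_vG)\,d\nu_L$, and $\nb_u=J_L^T\nb_\ph$. Let a
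star denote the adjoint in $L^2(\mu)$. The generator becomes
\begin{equation}\label{gen}
\begin{gathered}
\cL_L=\cA-\nb_v^*\nb_v-\jb{b_L,\nb_v}+\int_K^L\cB_{L'}\frac{dL'}{L'},\\
\cB_L=\nb_v^*B_L^T\nb_\ph-\nb_\ph^*B_L\nb_v .
\end{gathered}
\end{equation}
Here $e^{r\cA}F=F\circ S_r$, where $S_r$ is the flow of $\dt^2\ph+A\ph=0$. In
$L^2(\nu_K^L)$ we have
\begin{equation}\label{energy}
\jb{F,\cL_LF}=-\|\nb_vF\|_{L^2(\nu^L_K)}^2 .
\end{equation}

\subsection{Operators and symbols}
Let $\om_\s=\max(\om,\s^{-1})$, and define
\[
\Lambda=\s^{1/2}\operatorname{diag}(\om_\s^{-1},1),\qquad
\Gamma=\om^{-1}\operatorname{diag}(1,\om_\s),\qquad D=\Lambda\nb,\qquad\partial=\Gamma\nb .
\]
The derivative $D$ is adapted to the noise over a time $\s$, and $\partial$ to the
coefficients in \eqref{gen}. We have
\begin{equation}\label{gain}
D=\s^{1/2}\min(1,\s\om)\,\partial,\qquad[D_i,D_j^*]=(\Lambda^2\Sigma^{-1})_{ij},
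\qquad\Lambda^2\Sigma^{-1}\le\s .
\end{equation}
Put $|F|_k=\sum_{i\le k}\|D^iF\|$, using Hilbert--Schmidt norms for tensors.

A \emph{symbol of type} $(a,b)$ is a tame function $T$ on $\bE$ whose values are
operators $\bE^{\otimes b}\to\bE^{\otimes a}\otimes G$. Here $G$ is an auxiliary
Hilbert space, which lets operators be vector-valued. Its \emph{order} is $a+b$, and
\[
\Op(T)=(D^*)^a\,T\,D^b .
\]
We allow finite sums of symbols of different types. The tensor $\partial^cT$ has $c$
new slots, each of which may be regarded as an input or as an output. Let
$\|T\|_m(\bx)$ be the largest operator norm so obtained with $c\le m$. We say that $T$
has \emph{frequency at most} $L$ if it depends only on $E_L\times E_L$, and all its
slots lie in that space.

\begin{lemma}\label{LEM:comp}
Let $T,T'$ have orders $n,n'$, and let $m'=m+n+n'$. The product $\Op(T)\Op(T')$ has a
symbol $T''$ of order at most $n+n'$, with $\|T''\|_m\les\|T\|_{m'}\|T'\|_{m'}$. If
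$\Op(T)$ is scalar and $T$ has frequency at most $L$, the commutator has a symbol
$T'''$ of order at most $n+n'$, with
\[
\|T'''\|_m\les\big(\s+\s^{1/2}\min(1,\s L^\al)\big)\|T\|_{m'}\|T'\|_{m'} .
\]
\end{lemma}

\begin{proof}
In $(D^*)^aTD^b(D^*)^{a'}T'D^{b'}$, move the middle factors $D$ to the right, and the
middle factors $D^*$ to the left. We use \eqref{gain}, $D_iT'=T'D_i+(D_iT')$ and
$TD_i^*=D_i^*T+(D_iT)$. In each resulting term, some input or derivative slots of $T$
are contracted with output or derivative slots of $T'$.

Regard the derivative slots of $T$ as inputs, and those of $T'$ as outputs. The term is
then a composition of two operators, each tensored with an identity. This stays true
when further derivative slots are assigned arbitrarily, which proves the first bound.
By \eqref{gain}, a contraction of $D$ with $D^*$ gains $\s$. Any other contraction
gains $\s^{1/2}\min(1,\s L^\al)$, since it involves a slot of $T$. The term without
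contractions cancels in the commutator.
\end{proof}

\begin{lemma}\label{LEM:act}
If $T$ has order $n$, $\|T\|_m\prec s$ for all $m$, and $F$ is tame, then
\[
|\Op(T)F|_k\prec s|F|_{k+n}+O(M^{-\infty}).
\]
\end{lemma}

\begin{proof}
For tame $X$, interpolation between $L^2$ and $L^4$ bounds
$\|X\|_{L^{2+\delta}(\nu_K)}$ by $M^\ep\|X\|+M^{-p}$, if $\delta$ is small. By
H\"older's inequality, this deals with multiplication by $T$ and its derivatives. The
adjoint of $D$ in $L^2(\nu_K)$ is $D^\dagger=D^*+\jb{DW_K,\cdot}$, and integration by
parts gives
\[
\|D^\dagger X\|^2\le\|DX\|^2+\int\jb{X,\Lambda(\Sigma^{-1}+\nb^2W_K)\Lambda X}\,d\nu_K .
\]
The Hessian of $W_K$ has norm $\les K^2$, and $|\nb W_K|\prec K^3$. Hence
$\|D^*X\|\prec|X|_1+O(M^{-\infty})$. Iterate, using \eqref{gain}.
\end{proof}

Let $\Ad_r\cX=e^{r\cA}\cX e^{-r\cA}$. Then $\Ad_rD=O_rD$ and $\Ad_rD^*=D^*O_r^T$, where
$O_r=\Lambda S_{-r}^T\Lambda^{-1}$. Coefficients are composed with $S_r$. For
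$|r|\le\s$, the matrix
\begin{equation}\label{Sr}
\Lambda^{-1}S_r\Lambda=\Gamma^{-1}S_r\Gamma=
\begin{pmatrix}\cos r\om&\frac{\om_\s}\om\sin r\om\\[2pt]-\frac\om{\om_\s}\sin r\om&\cos r\om\end{pmatrix}
\end{equation}
is bounded, and hence so are $O_r$ and its inverse.

\subsection{Time averages of the interaction}
Let $\Psi(r)$ be the first component of $S_r\bx$. Let $\cB_L^0$ be defined as $\cB_L$,
with $\dd Z_L^0(\ph)$ in place of $B_L$. The next lemma is our only use of dispersion.

\begin{lemma}\label{LEM:count}
Suppose that $L\le M$ and $\s L^\al>4$. One can write $\Ad_r\cB^0_L=\Op(T_r)$, with
$T_r$ of type $(1,1)$ and frequency at most $L$, so that $\|T_r\|_m\prec M^C$ and, for
all intervals $I\subset[0,\s]$,
\[
\Big\|\int_IT_r\,dr\Big\|_m\prec\s^{-1}K^3L^{3-7\al/2}|I|^{1/2}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: choice of the symbol.}
For a linear functional $\ell$ on $\bE$, let $\ell^-$ be the derivative in the
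direction $\Sigma\ell$, and let $\ell^+=\ell-\ell^-$. Given four functionals
$\ell_0,\dots,\ell_3$ and $\{s,t,i,j\}=\{0,1,2,3\}$, put
\[
\cE_{st}=\ell_s^+\wick{\ell_i\ell_j}\ell_t^--\ell_t^+\wick{\ell_i\ell_j}\ell_s^-
=\wick{\ell_s\ell_i\ell_j}\ell_t^--\wick{\ell_t\ell_i\ell_j}\ell_s^- .
\]
The first expression has type $(1,1)$, and we call $s,t$ its \emph{outer legs}. The
second shows that $\cE_{st}+\cE_{tt'}=\cE_{st'}$. By definition,
$\Ad_r\cB_L^0=-3\la\int\cE_{10}\,dx$, with
\[
\ell_0=\dot Q_L\Psi(r,x),\qquad\ell_1=Q_L\partial_r\Psi(r,x),\qquad
\ell_2=\ell_3=Q_L\Psi(r,x).
\]

Expand in frequencies $k_0+\dots+k_3=0$, of dyadic sizes $N_i\les L$. Note that
$N_0\sim L$. Symmetrise over the leg $t\in\{1,2,3\}$ which carries $\partial_r$. Call
leg $i$ \emph{high} if $\om_i:=\jb{k_i}^\al\ge\s^{-1}$. Leg $0$ is high. We split each
high leg according to a sign $\epsilon_i$, using
\[
\widehat\Psi(r,k)=\om(k)^{-1}\sum_\pm e^{\pm ir\om(k)}\zeta_{k,\pm},\qquad
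\zeta_{k,\pm}=\tfrac12\big(\om(k)\widehat\ph(k)\mp i\widehat v(k)\big).
\]
The other legs are not split, and are given the sign $+$.

Call two legs a \emph{near pair} if both are high, their signs are opposite, and
$|k+k'|\le\min(|k|,|k'|)/100$. If there are near pairs among the legs $1,2,3$, select
one, $\{t,t'\}$, with $|k_t+k_{t'}|$ minimal. The terms in which $t$ and $t'$ carry
$\partial_r$ involve the same four functionals. We rewrite their sum using
\begin{equation}\label{null}
\epsilon_t\om_t\cE_{t0}+\epsilon_{t'}\om_{t'}\cE_{t'0}
=(\epsilon_t\om_t+\epsilon_{t'}\om_{t'})\cE_{t0}+\epsilon_{t'}\om_{t'}\cE_{t't}.
\end{equation}
This defines $T_r$. It is a Wick polynomial of degree two in $\Gamma^{-1}\bx$, and
clearly $\|T_r\|_m\prec M^C$.

On legs which are not high, the entries of \eqref{Sr} and the phases $e^{\pm ir\om}$
have bounded variation on $[0,\s]$. So each term of $\s\int_IT_r\,dr$ is given by a
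tensor with four legs, whose entries are bounded by a constant times
\begin{equation}\label{entry}
\frac{N_*^\al}{(N_0N_1N_2N_3)^\al}\,\Phi\Big(\sum\epsilon_i\om_i\Big),
\qquad\Phi(\Omega)=\frac{|I|}{1+|I||\Omega|}.
\end{equation}
Here $N_*$ is the smaller of the sizes of the outer legs. The first term on the right
of \eqref{null} has the additional factor $|k_t+k_{t'}|/N_t$.

\smallskip\emph{Step 2: sums over two legs.}
Take two legs of sizes $n_1\ge n_2$, with fixed signs and fixed total frequency $q$.
Uniformly in $\Omega$, and up to logarithms,
\begin{equation}\label{pair}
\sum_k\Phi\big(\pm\om(k)\pm\om(q-k)+\Omega\big)\les
\begin{cases}
n_2^3|I|&\text{always},\\
n_2^{3-\al}n_1/|q|&\text{always},\\
n_2^{3-\al}&\text{if near pairs are omitted}.
\end{cases}
\end{equation}
The first bound is trivial. It implies the others if a leg is not high, because then
$|I|\les n_2^{-\al}$. Otherwise we replace the sum by an integral, as $|\nb\om|\le1$
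and $|I|\le1$. In the variables $s_1=|k|$ and $s_2=|q-k|$, the volume element is
$2\pi|q|^{-1}s_1s_2\,ds_1ds_2$. The variable $s_1$ ranges over a length $\les n_2$,
and $\om'(s_2)\sim n_2^{\al-1}$. This gives the second bound, and the third if
$|q|\gtrsim n_1$. In the remaining case the signs agree. Then $|s_1-s_2|\le|q|$, and
we integrate first in $s_1+s_2$, or use polar coordinates if $q=0$.

\smallskip\emph{Step 3: operator norms.}
Divide the four legs into inputs and outputs, with the outer legs on opposite sides.
We claim that the square of the operator norm is $\les L^{6-7\al}|I|$, up to logarithms.

Suppose first that one side has three legs, of sizes $n_1\ge n_2\ge n_3$. Then
$n_1\sim L$. The remaining leg is outer, so the coefficient in \eqref{entry} is
$\les(n_1n_2n_3)^{-\al}$. The operator is block diagonal in the frequency of the
remaining leg, so it suffices to sum the squared entries with that frequency fixed. If
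$n_1\gg n_3$, these two legs are not a near pair. Otherwise the three sizes are
comparable, and two legs have equal signs. In both cases \eqref{pair} and
$\Phi\le|I|$ give
\[
L^{-2\al}n_2^{3-2\al}n_3^{3-3\al}|I|\les L^{6-7\al}|I| .
\]

Suppose next that each side has two legs. The operator is block diagonal in their
total frequency $q$, and we apply Schur's test. Let $P$ be the side not containing
leg $0$. Let $n'$ be the smaller size in $P$, and $n$ the smaller size on the other
side. Since $P$ contains an outer leg, the coefficient is $\les(Lnn')^{-\al}$. There
are three cases.

If $P$ is not a near pair, the first and third bounds in \eqref{pair} give
\[
L^{-2\al}n^{3-2\al}(n')^{3-3\al}|I|\les L^{6-7\al}|I| .
\]
If $P$ is the selected pair, the only term with outer legs on opposite sides is the
first term on the right of \eqref{null}. Its additional factor cancels the loss in the
second bound of \eqref{pair}, and we get the same estimate.

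If $P$ is a near pair other than the selected one, then all four sizes are comparable
to $L$. The selected pair has one leg on each side, and its total frequency is at most
$|q|$ in modulus. Fixing one side thus leaves $\les\jb q^3$ choices on the other. The
product of the two Schur sums of $\Phi$ is
$\les\jb q^3|I|\cdot L^{4-\al}\jb q^{-1}\les L^{6-\al}|I|$. The coefficient is
$\les L^{-3\al}$, so the claim follows.

\smallskip\emph{Step 4: the random variables.}
Under $\nu_K$, the modes of $\Gamma^{-1}\bx$ outside $E_K$ are Gaussian, with
covariance at most $1$, and independent of the other modes. The latter span a space of
dimension $\les K^3$, and have norm $\prec K^{3/2}$ by Lemma~\ref{LEM:max}. Inserting
them costs at most $K^3$.

For the Gaussian modes we use the random tensor estimate (compare \cite{DNY}). If one
or two slots of a tensor are contracted with a Wick product of standard Gaussians, the
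moments of the operator norm are bounded by the largest norm obtained by regarding
these slots as inputs or outputs, up to a power of the logarithm of the dimension.
This follows from decoupling and the noncommutative Khintchine inequality \cite{LPP}.
Step 3 bounds all these norms, for $T_r$ as well as for its derivatives.
\end{proof}

\begin{proposition}\label{PROP:driver}
Let $K\le L\le L'\le M$ and $r\in[0,\s]$. Then $\Ad_r\cB_L=\Op(T_{L,r})$, where
$T_{L,r}$ has type $(1,1)$ and frequency at most $L$, $\|T_{L,r}\|_m\prec M^C$, and
\begin{equation}\label{driver}
\Big\|\int_IT_{L,r}\,dr\Big\|_m\prec\Big(\frac{|I|}\s\Big)^{1/2}\times
\begin{cases}\s^{-1}g_L&\text{if }\s L^\al\le4,\\
\s^{-1/2}L^{-\ka}&\text{if }\s L^\al>4,\end{cases}
\end{equation}
for all intervals $I\subset[0,\s]$. Moreover, for all $c\ge0$,
\begin{equation}\label{drift}
|\partial^c(b_L\circ S_r)|\prec K^3,\qquad
|\partial^c((b_{L'}-b_L)\circ S_r)|\prec K^3g_L .
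\end{equation}
\end{proposition}

\begin{proof}
We have $\|P_L\Psi(r)\|_\infty\prec L^\theta$. For the modes outside $E_K$ this is a
Gaussian estimate. The other modes are controlled at $r=0$ by Lemma~\ref{LEM:max}, and
they move by $\prec\s K^3$. In view of \eqref{shift}, the bounds \eqref{Z2} and
\eqref{R} therefore apply at $\Theta_{K,L}\Psi(r)$, outside an event of probability
$O(M^{-\infty})$. On that event we use polynomial bounds.

By \eqref{Sr}, $\sup_x|\partial P_L\Psi(r,x)|\les L^\theta$. Let
$w_L=\Theta_{K,L}\Psi(r)-\Psi(r)$. The chain rule, \eqref{Z1} and Gronwall's
inequality give, by induction on $c$,
\[
\sup_x|\partial^cw_L(x)|\les(1+h_Lg_L)\log L\les h_L .
\]
Consequently the tensor-valued kernel of $\partial^c[B_L(\Psi(r))]$ has integral
$\les g_L$ in either of its two variables. By Schur's test, this bounds the operator
norm for any assignment of the derivative slots. Since
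\[
\cB_L=\s^{-1}\big(D_v^*B_L^T\om_\s D_\ph-D_\ph^*\om_\s B_LD_v\big),
\]
the first case of \eqref{driver} follows. The same bounds and \eqref{WMK} give
\eqref{drift}. Indeed, $\nb W_K$ and its derivatives are $\prec K^3$, while those of
$\nb(R_L\circ\Theta_{K,L})$ are $\prec L^{\al-10}$.

Now let $\s L^\al>4$. With $\ph_L=\Theta_{K,L}\ph$, we have
\[
B_L-\dd Z_L^0(\ph)=(J_L-1)\,\dd Z_L(\ph_L)+\dd(Z_L-Z_L^0)(\ph_L)
+\big[\dd Z^0_L(\ph_L)-\dd Z_L^0(\ph)\big].
\]
Multiply on the left by $\om_\s$, evaluate at $\Psi(r)$, and recall that $B_{L'}$ has
range in $E_{L'}$. The operator norms of the result and of its derivatives are
\[
\prec\s^{-1}g_L+L^\al g_L^2+L^{-\al}h_L(1+h_Lg_L)\les\s^{-1/2}L^{-\ka},
\]
by \eqref{expo}. So $\cB_L-\cB_L^0$ satisfies \eqref{driver}. For $\cB_L^0$ we apply
Lemma~\ref{LEM:count}, noting that $L^{3-7\al/2}=L^{-10\ka}$ and $L\ge K^{10/\ka}$.
\end{proof}

\subsection{Operators which almost commute with the flow}

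\begin{proposition}\label{PROP:int}
Let $K\le L\le L'\le M$. Assume either that $L'=L$, or that $L\ge M^{1/2}$ and
$\s=\s_*$. Let $F_t$ be a tame solution of $\dt F=\cL_LF$ on $[0,\s]$, with
$|F_t|_n\prec K^{\ka n/4}$ for all $n$. Let $\cY$ be an operator with a constant
bounded symbol of type $(0,k)$. Then there are an integer $j_0$, independent of $M$,
and a tame function $H_t$ such that
\[
H_0=\cY F_0,\qquad\|(\dt-\cL_{L'})H_t\|\les M^{-1},
\]
and, for $i=0,1$,
\begin{equation}\label{corr}
|H_t-(\Ad_t\cY)F_t|_i\prec M^{-1}+\sum_{j=1}^{j_0}K^{-\ka j}|F_t|_{k+i+2j}.
\end{equation}
If $\cY=1$, the sum in \eqref{corr} may be multiplied by $M^{-\ka/3}$.
\end{proposition}

\begin{proof}
Define
\[
\fM\cX=[\cL_L-\cA,\cX]+(\cL_{L'}-\cL_L)\cX,\qquad\fM_r=\Ad_r\fM\Ad_{-r},\qquad
\fM_I=\int_I\fM_r\,dr .
\]
Then $\cL_{L'}\cX-\cX\cL_L=[\cA,\cX]+\fM\cX$. Put $\cX^0_t=\Ad_t\cY$ and
\[
\cX_t^j=\int_{0<r_1<\dots<r_j<t}\fM_{r_1}\cdots\fM_{r_j}\Ad_t\cY\,dr,\qquad
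H_t=\sum_{j=0}^{j_0}\cX_t^jF_t .
\]
Differentiating, we find that $(\dt-\cL_{L'})H_t=-(\fM\cX_t^{j_0})F_t$.

By Lemma~\ref{LEM:comp}, $\fM_I$ raises the order of a symbol by at most two. We claim
that it multiplies the bounds on a symbol by
\begin{equation}\label{step}
K^{-\ka}(|I|/\s)^{1/2}.
\end{equation}
Consider the commutator with $\cB_\ell$, for $K\le\ell\le L$, and leave aside the
factor $(|I|/\s)^{1/2}$. If $\s\ell^\al>4$, Lemma~\ref{LEM:comp} and \eqref{driver}
give $\ell^{-\ka}$. If $\s\ell^\al\le4$, they give
\[
(\s+\s^{3/2}\ell^\al)\,\s^{-1}g_\ell\les\ell^{\al/2}g_\ell\le\ell^{-\ka}.
\]
Integrating in $d\ell/\ell$ yields $K^{-\ka}$. The friction and the drift $b_L$ have
integrated symbols bounded by $|I|/\s$ and $\s^{1/2}K^3|I|/\s$, and their commutators
gain $\s^{1/2}$. If $L'\ne L$, then by Proposition~\ref{PROP:driver} the product with
$\cL_{L'}-\cL_L$ contributes
\begin{equation}\label{small}
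\s_*^{-1}L^{-\ka}\le M^{-\ka/3}K^{-\ka}.
\end{equation}
This proves \eqref{step}.

We also have the trivial factor $M^C|I|/\s$. Interpolating, we may replace the exponent
$\frac12$ in \eqref{step} by some $\beta>\frac12$, at the cost of an arbitrarily small
power of $M$. We now use Young's argument \cite{Young}. Up to a null set, the simplex
$\{0<r_1<\dots<r_j<t\}$ is a disjoint union of boxes $I_1\times\dots\times I_j$ with
\[
\sum_{\text{boxes}}\ \prod_{i=1}^j(|I_i|/\s)^\beta\les_{j,\beta}1 .
\]
To see this for $j\ge2$, bisect $[0,t]$. This produces products of simplices of lower
dimension, which are handled by induction, and two copies of the simplex at half the
scale. The latter have relative weight $2^{1-j\beta}<1$, so we may iterate.

By H\"older's and Minkowski's inequalities, $\cX_t^j$ has a symbol of order at most
$k+2j$, all of whose seminorms are $\prec K^{-\ka j}$. Lemma~\ref{LEM:act} gives
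\eqref{corr}. It also bounds the remainder by
\[
M^CK^{-\ka j_0}K^{\ka(k+2j_0+2)/4},
\]
with $C$ independent of $j_0$. This is at most $M^{-2}$ if $j_0$ is large. If $\cY=1$,
the innermost commutator vanishes, and \eqref{small} gives the additional factor.
\end{proof}

\section{Construction of the Markov semigroup}

\subsection{Regularity of the truncated semigroups}
We keep the setting of Section~\ref{SEC:calc}, and write $F_t=e^{t\cL_L}F$, where
$K\le L\le M$. We consider two cases:
\begin{itemize}
\item[(a)] $|F|\le1$, and $t\ge t_0$ for an arbitrary fixed $t_0>0$;
\item[(b)] $\sup|\nb^kF|\les_kK^{2k}$ for all $k\ge0$, and $t\ge0$.
\end{itemize}
The starting point is a crude estimate, obtained from a Girsanov shift as in
\cite{FT,HM}.

\begin{lemma}\label{LEM:crude}
In both cases $\sup|\nb^kF_t|\les_kM^{Ck}$, with $C$ independent of $k$ and $t$.
\end{lemma}

\begin{proof}
The $k$-th derivatives of $\Theta_{K,L}$, of its inverse, and of the drift of
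\eqref{Ldyn} are $\les_k M^{Ck}$ for $k\ge1$. We may thus use the original variables.
For $t\le t_1:=M^{-2}$, in case (b), we differentiate the flow.

For $t\ge t_1$, it suffices to treat $t=t_1$ and bounded $F$. Given $\mathbf h\in\bE$,
let $z(r)$ be the cubic polynomial with $(z,z')(0)=\mathbf h$ and $(z,z')(t_1)=0$. If
$u$ solves \eqref{Ldyn} with data $\bu_0$, then $u+z$ solves it with data
$\bu_0+\mathbf h$ and noise $\xi+a$, where
\[
\sqrt2\,a=z''+z'+Az+\nb W_L(u+z)-\nb W_L(u).
\]
By Girsanov's theorem,
\[
F_{t_1}(\bu_0+\mathbf h)=\E\Big[F(\bu(t_1))\exp\Big(-\int_0^{t_1}\jb{a,\xi}\,dr
-\frac12\int_0^{t_1}|a|^2dr\Big)\Big].
\]
Now differentiate at $\mathbf h=0$, where $a=0$.
\end{proof}

\begin{proposition}\label{PROP:reg}
Let $\s=\s_*$. In both cases, $\sup_t|F_t|_k\prec1$ for every $k$.
\end{proposition}

\begin{proof}
By Lemma~\ref{LEM:crude}, the conclusion holds with $\s=M^{-2C}$ in place of $\s_*$. We
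show that if it holds for $\s'$, then it holds for $\s=\min(\s_*,\s'K^{\ka/6})$. A
bounded number of such steps reaches $\s_*$. The change from $\s'$ to $\s$ multiplies
$\Lambda$ by at most $K^{\ka/4}$. Hence $|F_t|_k\prec K^{\ka k/4}$, and
Proposition~\ref{PROP:int} applies with $L'=L$.

Fix an interval $[s,s+\s]$. Let $n_k=1+\sup|F_t|_k$ on this interval, and put
\[
d_k=1+\sum_{j=1}^{j_0}K^{-\ka j}n_{k+2j}.
\]
Apply \eqref{energy} and \eqref{equiv} to the function $H$ of
Proposition~\ref{PROP:int}. Since $D_v=\s^{1/2}\nb_v$, we obtain
\begin{equation}\label{Hen}
\sup_{t\le\s}\|H_t\|^2+\frac1\s\int_0^\s\|D_vH_t\|^2dt\les\|H_0\|^2+1 .
\end{equation}
First take $\cY=D^k$, starting at time $s$. As $O_t$ has a bounded inverse, \eqref{corr}
and \eqref{Hen} give
\begin{equation}\label{reg1}
\frac1\s\int_0^\s\|D_vD^kF_{s+t}\|^2dt\prec n_k^2+d_{k+1}^2 .
\end{equation}
Next take $\cY=D_vD^k$, starting at time $s+t$ and stopping at time $s+\s$. This gives
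\begin{equation}\label{reg2}
\|(\Ad_{\s-t}D_v)D^kF_{s+\s}\|\prec\|D_vD^kF_{s+t}\|+d_{k+1}.
\end{equation}
We have $\Ad_rD_v=\cos(r\om)D_v-\frac{\om_\s}\om\sin(r\om)D_\ph$. Uniformly in $\om$ and
$\s$,
\[
\frac1\s\int_0^\s\Big|x\cos(r\om)-y\,\frac{\om_\s}\om\sin(r\om)\Big|^2dr\gtrsim x^2+y^2 .
\]
Square \eqref{reg2}, average over $t$ and use \eqref{reg1}. The result is
\begin{equation}\label{reg3}
|F_{s+\s}|_{k+1}\prec n_k+d_{k+1}.
\end{equation}
In case (b), the same bound holds for $|F_t|_{k+1}$ with $t\le\s$, by \eqref{Hen} with
$\cY=D^{k+1}$.

Let $e_k$ be the infimum of all $e\ge0$ such that $\sup_t|F_t|_k\prec K^e$. In case
(a), we require this for each fixed $t_0>0$. Then $e_0=0$ and $e_k\le\ka k/4$. Since
$\s\to0$ as $M\to\infty$, \eqref{reg3} gives
\begin{equation}\label{rec}
e_l\le\max\Big(e_{l-1},\ \sup_{j\ge1}\,(e_{l+2j}-\ka j)\Big),\qquad l\ge1 .
\end{equation}
Fix $k\ge1$, and choose $l\ge k$ which maximises $e_l-\ka l/3$. Then
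$e_{l+2j}-\ka j\le e_l-\ka/3$ for all $j\ge1$, so \eqref{rec} forces $e_l\le e_{l-1}$.
If $l>k$, this contradicts maximality. Hence $l=k$ and $e_k\le e_{k-1}$. Therefore all
$e_k$ vanish.
\end{proof}

\subsection{Removal of the cutoff}
Let $\cP_t^M$ be the semigroup of the $M$-dynamics in the reference variables. It
preserves $\nu^M$. A \emph{cylinder function} is a function of finitely many modes
which is bounded together with all its derivatives.

\begin{proposition}\label{PROP:main}
The following estimates hold for large $M\le\bN$, uniformly in $N$.
\begin{enumerate}
\item[(i)] If $F$ is a bounded function on $\bE$, then for every $\ep>0$,
\[
\|\Sigma^{1/2}\nb\cP_1^MF\|_{L^2(\nu^M)}\les_\ep M^\ep\|F\|_\infty .
\]
\item[(ii)] If $F$ is a cylinder function and $M^{1/2}\le L\le M$, then
\[
\|\cP_t^MF-\cP_t^LF\|_{L^2(\nu^M)}\les_F(1+t)M^{-\ka/4}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
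(i) We have $|\Sigma^{1/2}\nb F|\le\s^{-3/2}|DF|$. The change of variables
$\Theta_{K,L_0}$ costs a further factor $\les K$. Proposition~\ref{PROP:reg} in case
(a) and \eqref{equiv} give a bound $\prec K\s_*^{-3/2}$. It remains to take $\eta$ small.

(ii) By \eqref{Z1}, the function $F\circ\Theta_{K,L_0}$ falls under case (b). Let $F_t$
be its evolution under $\cL_L$, so that $|F_t|_k\prec1$ for $\s=\s_*$. Apply
Proposition~\ref{PROP:int} with $L'=M$ and $\cY=1$, starting at any time $s$. Duhamel's
formula and \eqref{equiv} give
\[
\|e^{r\cL_M}F_s-F_{s+r}\|_{L^2(\nu_K^M)}\prec M^{-\ka/3},\qquad0\le r\le\s_* .
\]
The semigroup $e^{r\cL_M}$ contracts this norm. We add the errors over at most
$1+t\s_*^{-1}$ intervals, and use $\s_*^{-1}\le M^{\ka/20}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM}(i)]
\emph{Step 1: reduction to the $\bN$-dynamics.}
Since $U_{\bN}(x)\le x^4/4$, the unnormalised density of $\rho_N$ is at most that of
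$\nu_{\bN}$. They agree where $\|\Pi_Nu\|_\infty\le h_{\bN}$. By Lemma~\ref{LEM:max},
the two measures are $O(N^{-\infty})$ apart in total variation.

Consider the stationary $\bN$-dynamics on $[0,T]$. Lemma~\ref{LEM:max} on a time grid
of mesh $N^{-10}$, together with $\dt u=v$, shows that
$\sup_{t\le T}\|\Pi_Nu(t)\|_\infty<h_{\bN}$ with probability tending to $1$. On this
event it solves \eqref{NLWN}. We may therefore replace $\bu_N$ by the stationary
$\bN$-dynamics.

\smallskip\emph{Step 2: convergence in the reference variables.}
Fix $L$ and let $N\to\infty$. By Lemma~\ref{LEM:V}, $W_L$ and $Z_L$ converge locally
uniformly, with their derivatives. Hence $\nu^L$ converges in total variation, and
$\cP^L_tF$ converges pointwise for cylinder functions $F$. By Lemma~\ref{LEM:meas},
$\|\nu^{\bN}-\nu^L\|_{\rm TV}\les L^{-10}$. So $\nu^{\bN}$ converges in total variation
to a measure $\nu$. Summing Proposition~\ref{PROP:main}(ii) over the scales
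$L,L^2,L^4,\dots,\bN$ gives
\begin{equation}\label{tele}
\|\cP_t^{\bN}F-\cP_t^LF\|_{L^1(\nu^{\bN})}\les_F(1+t)L^{-\ka/4}.
\end{equation}

It follows that $\cP_t^{\bN}F$ converges in $L^1(\nu)$ to a limit $\cP_t^\infty F$. For
every bounded $G$, invariance gives
$\|\cP^{\bN}_tG\|_{L^1(\nu)}\le\|G\|_{L^1(\nu)}+o(1)\|G\|_\infty$. The convergence
therefore extends to all bounded measurable functions. It also extends to the
expressions
\[
F_0\,\cP^{\bN}_{t_1}\big(F_1\,\cP^{\bN}_{t_2}(F_2\cdots)\big).
\]
Thus $\cP^\infty_t$ is a Markov semigroup preserving $\nu$, and the finite-dimensional
distributions converge to those of its stationary process. None of the limits depends
on $\chi$.

\smallskip\emph{Step 3: the original variables.}
The field $Z_L$ depends only on frequencies at most $L$, and its values have
frequencies comparable to $L$. By \eqref{Z1} and $h_L\le L$, both its supremum and its
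Lipschitz constant on $H^{-1}$ are $\les g_L$. This is integrable against $dL/L$. Hence
$\Theta_{L_0,\bN}$ converges pointwise to a bi-Lipschitz bijection $\Theta$ of
$H^{-1}\times H^{-2}$. Let $\bu$ be the image under $\Theta$ of the process of Step 2.
It is a stationary Markov process with one-time law $\rho=\Theta_\#\nu$, and the
finite-dimensional distributions of $\bu_N$ converge to those of $\bu$.

Since $\theta+\ka<\frac34$, Lemma~\ref{LEM:meas} and \eqref{Z1} bound all moments of
$\|u_N(t)\|_{H^{-3/4}}$. All moments of $\|\dt u_N(t)\|_{H^{-2}}$ are bounded as well,
because $v_N(t)$ is a white noise. Interpolation and Kolmogorov's criterion give
tightness in $C(\R_+;H^{-1})$.

\smallskip\emph{Step 4: $\rho$ is not Gaussian.}
Take $1\ll L\ll N$ and a dyadic $K\sim L^{1/2}$. Let $\Delta_L=Q_L-Q_{L/2}$, which is a
nonnegative multiplier, and write $u=\Theta_{K,\bN}\ph$. The following estimates hold in
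every moment, up to factors $L^\ep$. By \eqref{Z1}--\eqref{shift},
\[
\Delta_Lu=\Delta_L\ph+w+O_{L^\infty}(h_Lg_L^2+g_L),\qquad
w=\la\int_{L/4}^{2L}\Delta_LA^{-1}\dot Q_\ell\wick{(Q_\ell\ph)^3}\frac{d\ell}\ell .
\]
Insert this into $G=\int\wick{(\Delta_Lu)^4}\,dx$. The term
$4\int\wick{(\Delta_L\ph)^3}w\,dx$ has size $L^{4\theta+3-4\al}$. Since
$\dot Q_\ell\le0$, Wick's theorem shows that its mean under $\mu$ is at most
$-cL^{4\theta+3-4\al}$. All other terms are smaller by a power of $L$; in particular
$\int\wick{(\Delta_L\ph)^4}\,dx$ has size $L^{4\theta-3/2}$. By Lemmas~\ref{LEM:max} and
\ref{LEM:meas}, so is the error made on replacing $\mu$ by the law of $\ph$.

Letting $N\to\infty$, we get $\int G\,d\rho<0$ for large $L$. The measure $\rho$ is even
and translation invariant. Under a Gaussian measure with these properties, $G$ has
nonnegative mean.
\end{proof}

\section{Ergodicity of the invariant measure}

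Proposition~\ref{PROP:main}(i) shows that the $M$-dynamics mixes within a small power
of $M$ in time. By \eqref{tele}, it is still close to the limit at such times.

\begin{proposition}\label{PROP:mix}
Let $K$ be dyadic and large, let $K\le M\le\bN$, and let $F$ be a function on $\bE$ with
$|F|\le1$. For all integers $T\ge1$ and all $\ep>0$,
\[
\Big\|\cP_T^MF-\int F\,d\nu^M\Big\|_{L^1(\nu^M)}\le C(K,\ep)M^\ep T^{-1/4}+CK^{-1}.
\]
\end{proposition}

\begin{proof}
All norms in this proof refer to $\nu^M$, and $\by_t$ is the stationary process. The
sequence $\|\cP_n^MF\|_2^2$ is nonincreasing and lies in $[0,1]$. So there is $n<T$ for
which $f=\cP_n^MF$ and $G=\cP_1^Mf$ satisfy
\[
\E|f(\by_1)-G(\by_0)|^2=\|f\|_2^2-\|G\|_2^2\le T^{-1}.
\]
For $c\in[-1,1]$ put $f_c=\cP_1^M\mathbf 1_{\{f>c\}}$, $G_c=\mathbf 1_{\{G>c\}}$ and
$\delta_c=\|f_c-G_c\|_1$. Then
\begin{equation}\label{level}
\int_{-1}^1\delta_c\,dc\le\E|f(\by_1)-G(\by_0)|\le T^{-1/2}.
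\end{equation}

Let $\phi:[0,1]\to[0,1]$ be smooth, equal to $0$ on $[0,\frac13]$ and to $1$ on
$[\frac23,1]$. Then $\|\phi(f_c)-G_c\|_1\les\delta_c$, and $\phi'(f_c)$ vanishes outside
a set of measure $\les\delta_c$. By Proposition~\ref{PROP:main}(i) and the
Cauchy--Schwarz inequality,
\[
\|\Sigma^{1/2}\nb\phi(f_c)\|_1\les_\ep M^\ep\delta_c^{1/2}.
\]
Let $\mu_K$ be $\mu$ conditioned on the convex set $\cG_K$. By Pr\'ekopa's theorem, its
marginal on $\bE$ has a log-concave density with respect to the Gaussian marginal. It
therefore satisfies the dimension-free Cheeger inequality of \cite{BL},
\[
\iint|H(\by)-H(\by')|\,d\mu_Kd\mu_K\les\int|\Sigma^{1/2}\nb H|\,d\mu_K .
\]
Take $H=\phi(f_c)$, and use Lemma~\ref{LEM:meas} to pass between $\mu_K$ and $\nu^M$.
This gives
\[
\iint|G_c(\by)-G_c(\by')|\,d\nu^Md\nu^M\le C(K,\ep)M^\ep\delta_c^{1/2}+CK^{-1}.
\]
Integrating in $c$ and using \eqref{level}, we obtain the claim for $G=\cP^M_{n+1}F$. It
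extends to time $T$ because $\cP_t^M$ contracts $L^1(\nu^M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM}(ii)]
Let $F$ be a cylinder function with $|F|\le1$. Combine Proposition~\ref{PROP:mix} with
\eqref{tele} and Lemma~\ref{LEM:meas}, and let $N\to\infty$. We obtain
\[
\Big\|\cP_T^\infty F-\int F\,d\nu\Big\|_{L^1(\nu)}
\le C(K,\ep)M^\ep T^{-1/4}+CK^{-1}+C(F)\,TM^{-\ka/4}.
\]
Choose $M=T^{8/\ka}$ and $\ep=\ka/64$. Let first $T\to\infty$ and then $K\to\infty$. The
left side tends to zero. Since $F$ is bounded, the same holds in $L^2(\nu)$. The
operators $\cP_t^\infty$ are contractions and cylinder functions are dense, so the
convergence extends to real times and to all $F\in L^2(\nu)$. Conjugating by $\Theta$
completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} I.~Bailleul, M.~Gubinelli, \emph{Unbounded rough drivers},
Ann. Fac. Sci. Toulouse Math. 26 (2017).

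\bibitem{BL} D.~Bakry, M.~Ledoux, \emph{L\'evy--Gromov's isoperimetric inequality for an
infinite dimensional diffusion generator}, Invent. Math. 123 (1996).

\bibitem{BDL} N.~Barashkov, G.~Di Ges\`u, P.~Laarne, \emph{$L^2$ convergence rates for
singular stochastic wave dynamics}, arXiv:2610.17815.

\bibitem{BBD} R.~Bauerschmidt, T.~Bodineau, B.~Dagallier, \emph{Stochastic dynamics and the
Polchinski equation: an introduction}, arXiv:2307.07619.

\bibitem{BDNY} B.~Bringmann, Y.~Deng, A.~Nahmod, H.~Yue, \emph{Invariant Gibbs measures for
the three dimensional cubic nonlinear wave equation}, Invent. Math. 236 (2024).

\bibitem{CMW} A.~Chandra, A.~Moinat, H.~Weber, \emph{A priori bounds for the $\Phi^4$
equation in the full sub-critical regime}, arXiv:1910.13854.

\bibitem{DNY} Y.~Deng, A.~Nahmod, H.~Yue, \emph{Random tensors, propagation of randomness,
and nonlinear dispersive equations}, Invent. Math. 228 (2022).

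\bibitem{DL} R.~DiPerna, P.-L.~Lions, \emph{Ordinary differential equations, transport
theory and Sobolev spaces}, Invent. Math. 98 (1989).

\bibitem{DGR} P.~Duch, M.~Gubinelli, P.~Rinaldi, \emph{Parabolic stochastic quantisation of
the fractional $\Phi^4_3$ model in the full subcritical regime}, arXiv:2303.18112.

\bibitem{EW} S.~Esquivel, H.~Weber, \emph{A priori bounds for the dynamic fractional
$\Phi^4$ model on $\T^3$ in the full subcritical regime}, preprint, 2024.

\bibitem{FT} J.~Forlano, L.~Tolomeo, \emph{On the unique ergodicity for a class of 2
dimensional stochastic wave equations}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem{GKOT} M.~Gubinelli, H.~Koch, T.~Oh, L.~Tolomeo, \emph{Global dynamics for the
two-dimensional stochastic nonlinear wave equations}, arXiv:2005.10570.

\bibitem{GP} M.~Gubinelli, N.~Perkowski, \emph{The infinitesimal generator of the stochastic
Burgers equation}, Probab. Theory Related Fields 178 (2020).

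\bibitem{HM} M.~Hairer, J.~Mattingly, \emph{The strong Feller property for singular
stochastic PDEs}, Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018).

\bibitem{KKS} G.~Keller, C.~Kopper, M.~Salmhofer, \emph{Perturbative renormalization and
effective Lagrangians in $\Phi^4_4$}, Helv. Phys. Acta 65 (1992).

\bibitem{KM} Y.-H.~Kim, E.~Milman, \emph{A generalization of Caffarelli's contraction theorem
via (reverse) heat flow}, Math. Ann. 354 (2012).

\bibitem{LL} B.~Li, J.~Lu, \emph{Entropic hypocoercivity via the Polchinski flow: an
application to the lattice sine-Gordon model}, arXiv:2610.35759.

\bibitem{Liu} R.~Liu, \emph{Weak universality of global dynamics for the fractional
hyperbolic $\Phi^4_3$-model}, arXiv:2610.15135.

\bibitem{LTW} R.~Liu, N.~Tzvetkov, Y.~Wang, \emph{Existence, uniqueness, and universality of
global dynamics for the fractional hyperbolic $\Phi^4_3$-model}, arXiv:2311.00543.

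\bibitem{LPP} F.~Lust-Piquard, G.~Pisier, \emph{Non commutative Khintchine and Paley
inequalities}, Ark. Mat. 29 (1991).

\bibitem{MW} A.~Moinat, H.~Weber, \emph{Space-time localisation for the dynamic $\Phi^4_3$
model}, Comm. Pure Appl. Math. 73 (2020).

\bibitem{Pol} J.~Polchinski, \emph{Renormalization and effective Lagrangians},
Nuclear Phys. B 231 (1984).

\bibitem{RSS} S.~Ryang, T.~Saito, K.~Shigemoto, \emph{Canonical stochastic quantization},
Progr. Theoret. Phys. 73 (1985).

\bibitem{Sh} Y.~Shenfeld, \emph{Exact renormalization groups and transportation of measures},
arXiv:2205.01642.

\bibitem{T1} L.~Tolomeo, \emph{Unique ergodicity for a class of stochastic hyperbolic
equations with additive space-time white noise}, Comm. Math. Phys. 377 (2020).

\bibitem{T2} L.~Tolomeo, \emph{Ergodicity for the hyperbolic $P(\Phi)_2$-model},
arXiv:2310.02190.

\bibitem{TW} P.~Tsatsoulis, H.~Weber, \emph{Spectral gap for the stochastic quantization
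equation on the 2-dimensional torus}, Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018).

\bibitem{Young} L.~C.~Young, \emph{An inequality of the H\"older type, connected with
Stieltjes integration}, Acta Math. 67 (1936).

\end{thebibliography}
\end{document}
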